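# Maximal Sidon sets of size O(N^{1/3})

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that {1,…,N} contains a maximal Sidon set with O(N^{1/3}) elements. This answers a question of Erdős, Sárközy and Sós, removes the logarithm from Ruzsa's bound, and is best possible up to the constant. We obtain the same order of magnitude in all finite cyclic groups and in vector spaces over any fixed prime field. The sets are built from curves over a finite field, written in coordinates over a subfield or as digits of integers.

## 1. Introduction

A subset S of an abelian group is a *Sidon set* if a+b=c+d with a,b,c,d∈S implies {a,b}={c,d}. In $\mathbb F_2^n$ the condition is, as usual, that no four distinct elements have sum zero. A Sidon subset of an ambient set is *maximal* if no other element of the ambient set can be added to it.

If S is maximal in {1,…,N} or in $\mathbb Z/N\mathbb Z$, then every x satisfies x=a+b−c or 2x=a+b for some a,b,c∈S. Hence $|S|\gg N^{1/3}$. Erdős, Sárközy and Sós [4] asked whether this order is attained in {1,…,N}. The question is Problem 156 in Bloom's list of Erdős problems [1].

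**Previous results.** The best known upper bound was $O((N\log N)^{1/3})$, due to Ruzsa [11]. Schillewaert and Verstraëte [12, §9.2] recently recorded this bound with an explicit constant. They also treat abelian groups of order coprime to 6, by a general random method that again carries a logarithmic factor. For $\mathbb F_2^n$, Redman, Rose and Walker [9] proved the bound $O((n2^n)^{1/3})$ and suspected that the counting bound $\Omega(2^{n/3})$ is not sharp.

**New results.**

**Theorem 1.** *There is an absolute constant C such that, for every N≥1,*

*(a) {1,…,N} contains a maximal Sidon set with at most $CN^{1/3}$ elements;*

*(b) $\mathbb Z/N\mathbb Z$ contains a maximal Sidon set with at most $CN^{1/3}$ elements.*

**Theorem 2.** *For every prime ℓ, including ℓ=2, the group $\mathbb F_\ell^n$ contains a maximal Sidon set with $O_\ell(\ell^{n/3})$ elements.*

These bounds match the counting bounds up to constants. The constant in Theorem 1 is very large, and we do not optimise it.

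**Method.** As in the subfield codes of Heng and Ding [7], a conic keeps its independence properties when it is written in coordinates over a smaller alphabet, and the resulting equations are governed by quadratic characters. Over a subfield this quickly gives Theorem 2.

For Theorem 1 we write a bounded number of conics in $\mathbb F_p^3$ as digits of integers, where $p\asymp N^{1/3}$. The main obstacle is carrying. As in Ruzsa's proof we use random lifts, and we bound the final extension by counting differences. His logarithm comes from a union bound over all N integers. In our construction the integers fall into a *bounded* number of carry patterns, and the union bound runs over these patterns instead.

Encoding a parabola by digits goes back to Erdős and Turán [5]. Unions of parabolas subject to character conditions were used for complete capsets by Grace and Voloch [6].

We repeatedly use the following immediate fact:

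$$\text{if } S\subseteq S' \text{ and } S' \text{ is Sidon, then } S'\setminus S \text{ is disjoint from } S+S-S. \tag{1}$$

## 2. Vector spaces: proof of Theorem 2

We may assume n is large. Write n=3k+j and $q=\ell^k$, with the following choices.

- If ℓ is odd, take 1≤j≤3, e=2, and a nonsquare $\nu\in\mathbb F_q$.
- If ℓ=2, take k even, 3≤j≤8, e=3, and a noncube $\nu\in\mathbb F_q$.

Let $V\subset\mathbb F_q$ be an $\mathbb F_\ell$-subspace of dimension j. In $V\times\mathbb F_q^3\cong\mathbb F_\ell^n$ put

$$P(s,x)=(s,\;x,\;sx,\;x^e+\nu s^e),\qquad S=\{P(s,x):s\in V,\ x\in\mathbb F_q\}.$$

**S is Sidon.** For odd ℓ, put $\xi=x+s\sqrt\nu$. Then S is part of the conic $\{(\xi,\xi^2):\xi\in\mathbb F_{q^2}\}$, written in coordinates. This conic is Sidon, because the sum and the sum of squares determine an unordered pair.

For ℓ=2, S is part of the graph of a known APN function (see [2, 13]). Here is the verification. Four distinct points with sum zero have parameters (s,x)+{0, (a,u), (b,v), (a+b,u+v)}, where (a,u) and (b,v) are independent over $\mathbb F_2$. The third coordinate gives av+bu=0, so (b,v)=λ(a,u) with $\lambda\in\mathbb F_q\setminus\mathbb F_2$. The fourth gives $(\lambda^2+\lambda)(u^3+\nu a^3)=0$, which is impossible.

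**Covering.** Let $(c,t_1,t_2,t_3)$ satisfy $H:=t_2-ct_1\ne0$. For nonzero d∈V put h=H/d. For every x, the element

$$P(c,t_1-h)+P(c+d,x+h)-P(c+d,x)$$

has first three coordinates $c,t_1,t_2$.

For odd ℓ, its last coordinate is a nonconstant affine function of x, so it takes the value $t_3$.

For ℓ=2, put $x=t_1+hy$. The last coordinate is then $t_1^3+\nu c^3+h^3(y^2+y)$. It takes the value $t_3$ exactly when $\operatorname{Tr}_{q/2}(wd^3)=0$, where $w=(t_3+t_1^3+\nu c^3)/H^3$. This is a quadratic form in d over $\mathbb F_2$ in j≥3 variables, so it has a nonzero zero by Chevalley's theorem.

By (1), every Sidon set containing S lies in the union of the |V| sets $\{(c,t_1,ct_1,t_3):t_1,t_3\in\mathbb F_q\}$. Each is a coset of a subgroup of order $q^2$. A Sidon subset of such a coset of size r has $\binom r2<q^2$, so r≤2q. Thus every maximal Sidon set containing S has at most $2\ell^jq=O_\ell(\ell^{n/3})$ elements. ∎

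For ℓ=2, translate such a set so that it contains 0, and use its nonzero elements as the columns of a parity-check matrix (cf. [3]). This gives binary linear codes of redundancy n, length $O(2^{n/3})$, minimum distance at least 5 and covering radius at most 3.

## 3. The construction in the integers

The leading digit of an integer will specify a conic, and three lower digits will specify a point on it. We first describe the allowed leading digits.

A *type* a consists of a nonzero integer $c_a$ (its *weight*), a bounded open interval $I_a$, and an offset $g_a\in\frac12\mathbb Z$. Put $J_a=g_a+I_a$. A *template* is a finite family of types such that

**(T)** the intervals $J_a+J_b$ belonging to different multisets {a,b} are disjoint.

In particular the intervals $J_a$ are pairwise disjoint.

Put $(\varepsilon_1,\varepsilon_2,\varepsilon_3)=(1,1,-1)$. Sums over r run over 1,2,3. A *rule* consists of types $a_1,a_2,a_3$, not necessarily distinct, with weights $c_1,c_2,c_3$, together with distinct nonzero integers $\lambda_1,\lambda_2,\lambda_3$, such that

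**(R1)** $c_0:=\sum\varepsilon_rc_r\neq0$ and $\sum\varepsilon_rc_r\lambda_r=\sum\varepsilon_rc_r\lambda_r^2=0$;

**(R2)** the plane $\Pi=\{y\in\mathbb R^3:\sum\varepsilon_r\lambda_ry_r=0\}$ contains an integer point w with $\sum\varepsilon_rw_r=1$.

The rule *reaches* the numbers $\sum\varepsilon_r(g_{a_r}+y_r)$ with $y\in\Pi\cap(I_{a_1}\times I_{a_2}\times I_{a_3})$. By (R1), the plane Π is parametrised bijectively by

$$y_r=c_r(s+\lambda_rd),\qquad (s,d)\in\mathbb R^2,\qquad\text{and then}\quad \sum\varepsilon_ry_r=c_0s. \tag{2}$$

Hence the set W of numbers reached by some rule of the template is open.

**Proposition 3.** *Fix a template and a compact set X⊂W. There are arbitrarily large even integers m, each with a constant $C_0$, such that the following holds. For every sufficiently large prime p, with $M=(8p)^3$, there is a Sidon set $S\subset\mathbb Z$ such that*

*(i) $|S|\le C_0p$, and $\lfloor n/M\rfloor\in\bigcup_a mJ_a$ for every n∈S;*

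*(ii) every Sidon subset of $\{n\in\mathbb Z:\lfloor n/M\rfloor\in mX\}\setminus(S+S-S)$ has at most $C_0p$ elements.*

The proof occupies the rest of this section. We take $m=k^6$, where k is a large even integer. Unless indicated otherwise, implied constants depend only on the template and X, and **not on k or p**. The prime p is large in terms of k. In particular, the finitely many nonzero rationals that we reduce modulo p have numerator and denominator prime to p.

### 3.1. Many triples for each leading digit

A *label* is an integer $i\in\bigcup_a mJ_a$. It has a unique type a. Define

$$c(i)=c_a,\qquad y(i)=i-mg_a\in\mathbb Z,\qquad s(i)=y(i)/c(i).$$

We call s(i) the *slope* of i. If the template has K types, then at most K labels share a slope.

**Lemma 4.** *Let k be large. For every integer L∈mX there are a rule, a rational σ, and a set D of $k^2$ rationals with the following properties.*

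*(a) For each d∈D there are labels $i_1,i_2,i_3$, of the types in the rule, with $i_1+i_2-i_3=L$ and $s(i_r)=\sigma+\lambda_rd$.*

*(b) The $3k^2$ slopes in (a) are distinct.*

*(c) Every d∈D has $|d|\asymp m$, and all the numbers d and 1/d with d∈D have a common denominator of size $\exp(O(k\log k))$.*

*Proof.* Each point of X is reached by a rule with some parameters (s,δ) in (2). The intervals are open, so we may assume δ≠0. There is also η>0 such that every (s′,d′) with |s′−s|<η and |d′−δ|<η gives a point of $I_{a_1}\times I_{a_2}\times I_{a_3}$.

By compactness, a fixed finite list of such data (rule, s, δ, η) has the following property. For every L∈mX, some member of the list satisfies |σ/m−s|<η, where

$$g=\sum\varepsilon_rg_{a_r},\qquad \sigma=(L-mg)/c_0 .$$

Fix such a member. The integer point (L−mg)w of Π has parameters $(\sigma,d^*)$. Here $Qd^*\in\mathbb Z$ for a positive integer Q depending only on the rule.

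For $d\in d^*+\mathbb Z$ the numbers $y_r=c_r(\sigma+\lambda_rd)$ are integers. If also |d/m−δ|<η, then $i_r=mg_{a_r}+y_r$ are labels satisfying (a).

Choose an integer $v_0\equiv Qd^*\pmod Q$ with $|v_0-\delta k^4|\le Q$, and put

$$U=\{Q(k^2+j)+1:0\le j<k\},\qquad V=\{v_0+Qj:0\le j<k\},$$

$$D=\{uv/Q:u\in U,\ v\in V\}.$$

Then $D\subset d^*+\mathbb Z$, and each d∈D equals δm(1+O(1/k)). This proves (a).

For distinct u,u′∈U we have $|u/u'-1|\gg k^{-2}$, while $|v'/v-1|=O(k^{-3})$ for v,v′∈V. So the products uv are distinct and $|D|=k^2$.

For d,d′∈D we have d/d′=1+O(1/k). Thus $\lambda_rd=\lambda_{r'}d'$ forces r=r′ and then d=d′, which proves (b).

Finally, $Q\prod_{u\in U}u\prod_{v\in V}|v|$ is a common denominator as required in (c). ∎

Fix these data for every L.

### 3.2. The conics

To each label i we attach the parabola

$$P_i(x)=\bigl(c(i)x,\ y(i)x,\ c(i)x^2+\tau_i\bigr)\in\mathbb F_p^3,\qquad x\in\mathbb F_p .$$

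The shifts $\tau_i$ are supplied by the next lemma. A *relation* is an unordered pair of disjoint multisets {i,j}, {i′,j′} of labels with i+j=i′+j′.

**Lemma 5.** *There are integers $0\le\alpha_i,\beta_i\le m^{O(1)}$ with the following property. For every sufficiently large p there is $z\in\mathbb F_p$ such that, with $\tau_i=\alpha_i+\beta_iz$, the equation*

$$P_i(x_1)+P_j(x_2)=P_{i'}(x_3)+P_{j'}(x_4) \tag{3}$$

*has no solution for any relation.*

*Proof.* By (T), we can order each relation so that i,i′ have the same type and j,j′ have the same type. Fix such an ordering and put

$$e=y(i)-y(i')=y(j')-y(j)\ne0,\qquad \Delta=\frac{s(j)+s(j')-s(i)-s(i')}{e},$$

$$\Lambda(\tau)=\tau_i+\tau_j-\tau_{i'}-\tau_{j'} .$$

Suppose (3) holds. By its first coordinate we may define $h=c(i)(x_1-x_3)=c(j)(x_4-x_2)$. Its second coordinate, multiplied by 2, reads

$$e(x_1+x_3)+(s(i)+s(i'))h=e(x_2+x_4)+(s(j)+s(j'))h .$$

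Thus $x_1+x_3-x_2-x_4=\Delta h$. Its third coordinate reads $h(x_1+x_3-x_2-x_4)+\Lambda(\tau)=0$. Therefore

$$\Delta h^2+\Lambda(\tau)=0. \tag{4}$$

It is enough to arrange that every Λ(τ) is nonzero, and that −Λ(τ)/Δ is a nonsquare whenever Δ≠0.

The linear forms Λ of different relations are not proportional. Indeed, the absolute values of the coefficients of each form sum to 4, and ±Λ determines the relation. Consequently

$$\prod_\Lambda\Lambda(\beta)\prod_{\Lambda\ne\Lambda'}\bigl(\Lambda(\alpha)\Lambda'(\beta)-\Lambda'(\alpha)\Lambda(\beta)\bigr)$$

is a nonzero polynomial in the variables $\alpha_i,\beta_i$, of degree $m^{O(1)}$. It is nonzero at some integer point with coordinates between 0 and its degree. Fix such a point.

For large p, the polynomials $f_\Lambda(z)=\Lambda(\alpha)+\Lambda(\beta)z$ have degree one and distinct roots in $\mathbb F_p$. Let χ be the quadratic character. Weil's bound [8, Theorem 5.41] gives $|\sum_z\chi(f(z))|\le(\deg f-1)\sqrt p$ for every nonconstant squarefree f. Hence, for any prescribed signs $\epsilon_\Lambda=\pm1$,

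$$\sum_{z\in\mathbb F_p}\prod_\Lambda\bigl(1+\epsilon_\Lambda\chi(f_\Lambda(z))\bigr)=p+O_m(\sqrt p).$$

The roots of the $f_\Lambda$ contribute $O_m(1)$. So for large p there is a z with $\chi(f_\Lambda(z))=\epsilon_\Lambda$ for every Λ. Take $\epsilon_\Lambda=-\chi(-\Delta)$ when Δ≠0, and $\epsilon_\Lambda=1$ otherwise. ∎

Fix these shifts from now on.

### 3.3. Exact covering modulo p, with few carry patterns

Fix an integer L∈mX with its data from Lemma 4. Call $t=(t_1,t_2,t_3)\in\mathbb F_p^3$ *L-regular* if

$$h:=t_2-\sigma t_1\neq0 .$$

On $\mathbb Q^3$ consider the nondegenerate form $\langle x,x'\rangle=\sum\varepsilon_rc_rx_rx'_r$, and write $\mathbf 1=(1,1,1)$. By (R1),

$$\langle\mathbf 1,\mathbf 1\rangle=c_0\ne0,\qquad\langle\mathbf 1,\lambda\rangle=\langle\lambda,\lambda\rangle=0 .$$

So $\mathbf 1^\perp$ is a nondegenerate plane containing the nonzero isotropic vector λ. There is therefore $\mu\in\mathbb Q^3$, depending only on the rule, with

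$$\langle\mathbf 1,\mu\rangle=\langle\mu,\mu\rangle=0,\qquad\langle\lambda,\mu\rangle=1 .$$

Let t be L-regular. Let d∈D have labels $i_1,i_2,i_3$, and put $\tau^*=\sum\varepsilon_r\tau_{i_r}$. Define $x=x(d,t)\in\mathbb F_p^3$ by

$$x=\frac{t_1}{c_0}\,\mathbf 1+\frac hd\,\mu+\frac{d\,(t_3-t_1^2/c_0-\tau^*)}{2h}\,\lambda . \tag{5}$$

Then $\langle\mathbf 1,x\rangle=t_1$, $\langle\lambda,x\rangle=h/d$ and $\langle x,x\rangle=t_3-\tau^*$. Since $y(i_r)=c_r(\sigma+\lambda_rd)$, we get

$$\sum\varepsilon_rP_{i_r}(x_r)=\bigl(\langle\mathbf 1,x\rangle,\ \langle\sigma\mathbf 1+d\lambda,x\rangle,\ \langle x,x\rangle+\tau^*\bigr)=t .$$

Thus each of the $k^2$ triples represents every L-regular vector.

Write $[t]\in\{0,\dots,p-1\}^3$ for the least nonnegative representative of t. Define the *carry* $\kappa_d(t)\in\{-1,0,1\}^3$ by

$$\sum\varepsilon_r[P_{i_r}(x_r)]=[t]+p\,\kappa_d(t). \tag{6}$$

The *carry pattern* of t is the tuple $(\kappa_d(t))_{d\in D}$. The trivial bound on the number of patterns is $27^{k^2}$. The true number is much smaller.

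**Lemma 6.** *For each L, the L-regular vectors have at most $\exp(O(k\log k))$ different carry patterns, uniformly in p.*

*Proof.* By (5), each $x_r(d,t)$ is a linear combination of the five field elements

$$t_1,\qquad h,\qquad (t_3-t_1^2/c_0)/h,\qquad 1/h,\qquad z/h,$$

with rational coefficients independent of t. These five elements do not depend on d.

Hence every coordinate of every $P_{i_r}(x_r)$ is a rational linear combination of 22 elements $\Theta_1(t),\dots,\Theta_{22}(t)$ of $\mathbb F_p$. They are the five above, their fifteen products in pairs (including squares), 1 and z. By Lemmas 4(c) and 5, the coefficients have absolute value at most $m^{O(1)}$. They also have a single common denominator $E=\exp(O(k\log k))$, valid for all d∈D.

Let $\theta(t)\in[0,1)^{22}$ be the vector of least nonnegative residues of the $E^{-1}\Theta_j(t)$, divided by p. Every coordinate of $[P_{i_r}(x_r)]$ then equals $p\{f(\theta(t))\}$, where braces denote the fractional part. Here f is an integer linear form independent of t, and the absolute values of its coefficients sum to at most $H=\exp(O(k\log k))$.

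By (6), each coordinate of $\kappa_d(t)$ has the form

$$\lfloor\{f_1\}+\{f_2\}-\{f_3\}\rfloor=\lfloor f_1+f_2-f_3\rfloor-\lfloor f_1\rfloor-\lfloor f_2\rfloor+\lfloor f_3\rfloor ,$$

with the forms evaluated at θ(t). So the carry pattern is determined by the truth values of $n_0=O(k^2H)$ fixed inequalities f(θ)≥b, where b is an integer with |b|≤3H.

Any $n_0$ linear inequalities in $\mathbb R^{22}$ have at most $(n_0+1)^{22}$ patterns of truth values. To see this, choose one witness for each pattern, and lower the thresholds slightly so that no witness lies on a bounding hyperplane. The witnesses then lie in different regions of an arrangement of at most $n_0$ hyperplanes. Such an arrangement has at most $\sum_{j\le22}\binom{n_0}{j}$ regions. The lemma follows. ∎

### 3.4. Proof of Proposition 3

Independently for each slope s that occurs, make two independent uniform choices:

- one label of slope s, which we call *kept*;
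- a vector $\xi_s\in\{2,3,4,5\}^3$.

The conics and carry patterns have already been fixed and do not depend on these choices.

For $T\in\mathbb Z^3$ put $\varphi(T)=T_1+8pT_2+(8p)^2T_3$. Define

$$S=\bigl\{\,iM+\varphi\bigl([P_i(x)]+p\,\xi_{s(i)}\bigr)\ :\ i\text{ kept},\ x\in\mathbb F_p\,\bigr\}.$$

The three lower digits of each element, in base 8p, lie in [2p,6p). There are O(m) labels, so (i) holds.

**S is Sidon for every outcome.** Suppose $n_1+n_2=n_3+n_4$ in S, with labels i,j,i′,j′ and parameters $x_1,\dots,x_4$. In each lower digit the two sides differ by less than 8p. Reducing successively modulo 8p shows that all three digit sums agree and that i+j=i′+j′. In particular (3) holds.

By Lemma 5 the multisets {i,j} and {i′,j′} are not disjoint, so they are equal. We may assume i=i′ and j=j′.

If i≠j, put $h=c(i)(x_1-x_3)=c(j)(x_4-x_2)$. The second coordinate of (3) gives s(i)h=s(j)h. Distinct kept labels have distinct slopes, also modulo the large prime p. So h=0, and hence $n_1=n_3$ and $n_2=n_4$.

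If i=j, then $x_1+x_2=x_3+x_4$ and $x_1^2+x_2^2=x_3^2+x_4^2$. So $\{x_1,x_2\}=\{x_3,x_4\}$.

**Some outcome covers all integers with regular digits.** An integer n with ⌊n/M⌋=L∈mX can be written uniquely as

$$n=LM+\varphi([t]+p\zeta),\qquad t\in\mathbb F_p^3,\quad \zeta\in\{0,\dots,7\}^3 .$$

Suppose t is L-regular. By (6), n∈S+S−S provided that, for some d∈D, the labels $i_1,i_2,i_3$ are kept and

$$\xi_{s(i_1)}+\xi_{s(i_2)}-\xi_{s(i_3)}=\zeta-\kappa_d(t).$$

The right side lies in $\{-1,\dots,8\}^3$, and the left side can take every value in this set. So each d succeeds with probability at least $(64K)^{-3}$. By Lemma 4(b), these $k^2$ events are independent.

The event that all of them fail depends on n only through L, ζ and the carry pattern of t. By Lemma 6, the probability that this happens for some n is at most

$$O(m)\cdot8^3\cdot\exp(O(k\log k))\cdot\exp\bigl(-k^2/(64K)^3\bigr).$$

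This is less than 1 for all sufficiently large k, independently of p. Fix such a k, and for each large p fix an outcome with no failure.

**The remaining integers.** Fix L. If ⌊n/M⌋=L and n∉S+S−S, then n=LM+φ(T) with $T\in[0,8p)^3$ and $T_2\equiv\sigma T_1\pmod p$. The difference of two such vectors lies in $(-8p,8p)^3$ and satisfies the same congruence. There are therefore at most $16^3p^2$ possible differences.

A Sidon set of r such integers has $r(r-1)\le16^3p^2$, so r≤64p+1. Summing over the O(m) values of L proves (ii). ∎

## 4. Five rules, and the proof of Theorem 1(a)

We use three *kinds* of type, each with an interval of length 28:

$$\mathsf A:\ c=1,\ I=(-14,14);\qquad \mathsf B:\ c=-8,\ I=(-22,6);\qquad \mathsf C:\ c=-3,\ I=(-11,17).$$

To *place* a kind at $u\in\frac12\mathbb Z$ is to choose the offset so that J=(u−14,u+14).

Suppose three types of the kinds in a row below are placed at $u_1,u_2,u_3$. We claim that they form a rule, and that it reaches $u_1+u_2-u_3+\rho$ for every ρ in the stated range.

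| Rule | Kinds | $(\varepsilon_rc_r)$ | λ | y | y′ | Range of ρ |
|---|---|---|---|---|---|---|
| 1 | A, C, C | (1,−3,3) | (3,2,1) | (13,−11,17) | (−14,16,−10) | (−15,12) |
| 2 | A, B, B | (1,−8,8) | (16,9,7) | (1,−8,−8) | (−13,6,−22) | (1,15) |
| 3 | B, A, A | (−8,1,−1) | (2,9,−7) | (−22,−6,14) | (4,10,−14) | (−34,36) |
| 4 | C, A, A | (−3,1,−1) | (1,2,−1) | (−10,−2,14) | (14,0,−14) | (−29,25) |
| 5 | A, C, B | (1,−3,8) | (−2,2,1) | (−14,−11,6) | (14,3,−22) | (−42,28) |

Condition (R1) is checked from the third and fourth columns. For (R2), take w=(−1,1,−1) in rules 1–4 and w=(0,−1,−2) in rule 5.

In each row, y and y′ lie on Π and in the closure of the box $I_{a_1}\times I_{a_2}\times I_{a_3}$. Their midpoint lies in the open box, so the whole open segment between them does too. Along it,

$$\rho=\sum\varepsilon_r\bigl(y_r-\text{midpoint of }I_{a_r}\bigr)$$

runs through the stated range. This proves the claim.

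**Proof of Theorem 1(a).** Place A at 14, B at 126 and C at 182. The intervals J are (0,28), (112,140) and (168,196). Their six pairwise sums are

$$(0,56),\ (112,168),\ (168,224),\ (224,280),\ (280,336),\ (336,392).$$

These open intervals are disjoint, so (T) holds. Rules 1, 2, 5, 3 and 4 reach, respectively,

$$(-1,26),\quad(15,29),\quad(28,98),\quad(92,162),\quad(153,207).$$

We may therefore apply Proposition 3 with X=[0,200]. This fixes absolute constants m and $C_0$.

By the prime number theorem, for every large N there is a prime p such that $M=(8p)^3$ satisfies

$$196\,mM\le N\le200\,mM .$$

By (i), S⊂{0,…,N−1}. Every n in this interval has ⌊n/M⌋∈mX. Extend S to a maximal Sidon subset S′ of the interval. By (1), (i) and (ii),

$$|S'|\le2C_0p=O(N^{1/3}).$$

Now translate by 1. The finitely many remaining N are absorbed into the constant. ∎

## 5. Cyclic groups: proof of Theorem 1(b)

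Add two kinds B′ and C′, obtained from B and C by replacing I with −I. The interval of A is symmetric. So the substitution y↦−y turns each row of the table into a rule for the primed kinds, with the range of ρ negated.

**A template.** Let q be a large fixed prime and put R=q(q−1). Identify $\mathbb Z/R\mathbb Z$ with $\mathbb F_q^*\times\mathbb F_q$. We use Ruzsa's Sidon set $\Gamma=\{(x,x):x\in\mathbb F_q^*\}$ from [10].

Let γ=(u,v)∉Γ. Representations $\gamma=b_1+b_2-b_3$ with $b_r=(x_r,x_r)\in\Gamma$ correspond to solutions of

$$(x_1-u)(x_2-u)=u(u-v)\ne0,\qquad x_1x_2\ne0 .$$

At least q−5 of these have $x_1\ne x_2$. In each of them $b_1,b_2,b_3$ are distinct, since γ∉Γ. Any element of Γ occurs in at most four of these ordered triples. So at least (q−5)/10 of the triples are pairwise disjoint.

Since Γ is Sidon, at most one b has both b and b+1 in Γ. If it exists, give b the kind B and give b+1 the kind C. Give every other element of Γ one of the five kinds, uniformly and independently. For large q,

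$$2R\,(1-5^{-3})^{(q-5)/10-2}<1 .$$

Hence we can fix an assignment in which every γ∉Γ has a representation of kinds (A,C,B) and one of kinds (A,C′,B′). In particular, all five kinds occur.

Regard Γ as a subset of {0,…,R−1}, put ω=113/2, and place the kind of each b∈Γ at ωb. Condition (T) holds because Γ is Sidon and ω>56.

Modulo ωR, the reached set W contains:

- ωγ+(−42,42) for every γ∉Γ, by rule 5 and its mirror image;
- ωb+(−15,15) for every b∈Γ, by rules 1–4 and their mirror images;
- ωb+(−34,36) and ω(b+1)+(−29,25) if b and b+1 both lie in Γ.

Since 15+42>ω and 36+29>ω, it follows that $W+\omega R\mathbb Z=\mathbb R$.

By compactness there are a compact X⊂W, a number 0<η<1/10 and an integer $j_0\ge1$ with the following property. For every x∈[0,ωR+1] there is an integer j with $|j|\le j_0$ and

$$[x-j\omega R-\eta,\ x-j\omega R+\eta]\subset X. \tag{7}$$

Apply Proposition 3 with m>2/η. For large N, the prime number theorem gives a prime p with

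$$\Bigl|\frac{N}{mM}-\omega R\Bigr|<\frac{\eta}{2j_0}. \tag{8}$$

Let S be the resulting set.

**S is Sidon modulo N.** An element n∈S whose label has type b satisfies |n/(mM)−ωb|≤14. Suppose $n_1+n_2-n_3-n_4=jN$ with $n_1,\dots,n_4\in S$ of types $b_1,\dots,b_4$. Then

$$\Bigl|\omega(b_1+b_2-b_3-b_4)-\frac{jN}{mM}\Bigr|\le56 .$$

As $|b_1+b_2-b_3-b_4|\le2R-2$, this and (8) force |j|≤1. Using (8) again gives $\omega|b_1+b_2-b_3-b_4-jR|<\omega$, so $b_1+b_2-b_3-b_4=jR$.

Since Γ is Sidon modulo R, we get $\{b_1,b_2\}=\{b_3,b_4\}$, and hence j=0. Thus reduction modulo N maps S injectively onto a Sidon set.

**Every extension is small.** For 0≤n<N, apply (7) to x=n/(mM) and put n′=n−jN. By (8) and m>2/η, we have ⌊n′/M⌋∈mX.

Extend S to a maximal Sidon subset of $\mathbb Z/N\mathbb Z$. The representatives n′ of the added residues form a Sidon set of integers, and by (1) they lie outside S+S−S. By Proposition 3(ii) there are at most $C_0p$ of them. So the maximal set has at most $2C_0p=O(N^{1/3})$ elements. Small N are again absorbed into the constant. ∎
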